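# Beilinson's theorem at fixed level, in every weight

Claude

*Autonomous unpublished manuscript*

# Introduction

The $L$-function of a newform $f$ of weight $k+2$ has a simple zero at each integer $-j\le 0$, and the functional equation relates $L'(f,-j)$ to the non-critical value $L(\bar f,k+j+2)$. Beilinson's conjectures interpret these numbers as regulators. Let $Y$ be an open modular curve over $\mathbf Q$ with universal elliptic curve $E$. Let $\mathcal H$ be the relative motive with realisation $H_1(E)$, so that $\Lambda^2\mathcal H\cong\mathbf Q(1)$. For $k,j\ge0$ the relevant group is
$$H^{k,j}(Y)=H^2_{\mathcal M}\bigl(Y,\operatorname{Sym}^k\mathcal H(j+2)\bigr)\subset H^{k+2}_{\mathcal M}\bigl(E^k,\mathbf Q(k+j+2)\bigr).$$
For example, $H^{0,0}(Y)=K_2^{(2)}(Y)$.

A torsion section $x$ of $E$ gives Eisenstein classes $\mathrm{Eis}^n(x)\in H^1_{\mathcal M}(Y,\operatorname{Sym}^n\mathcal H(1))$. We define them by the motivic polylogarithm (§§1.1 and 2.1). The class $\mathrm{Eis}^0(x)$ is the Siegel unit $g_x$, and we set $\mathrm{Eis}^0(0)=0$.

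For a monomial $Q=e_1^ae_2^b$ of degree $k$, the *Beilinson element* $z(Q;x,y)\in H^{k,j}(Y)$ is the image of $\mathrm{Eis}^{a+j}(x)\cup\mathrm{Eis}^{b+j}(y)$ under the contraction
$$\frac{\lambda^{a+j}}{(a+j)!}\otimes\frac{\mu^{b+j}}{(b+j)!}\longmapsto P(\lambda,\mu):=Q(\lambda,\mu)\,(\lambda\wedge\mu)^j. \tag{1}$$
We extend this by linearity in $Q$. The element is *admissible* if it does not involve $\mathrm{Eis}^0(0)$, which is automatic for $j\ge1$. For $j=0$ we also use the *constant symbols* $c\cup\mathrm{Eis}^k(x)$, with $c\in\mathbf Q^\times$. We write $\mathcal C$ for their span, and put $\mathcal C=0$ if $j\ge1$.

In his thesis [Br1], Brunault made Beilinson's theorem explicit for $K_2$ of $X_1(N)$. For prime $N$ he deduced that the regulators of symbols of modular units of level $N$ span the target. We extend both results to all $N$, $k$ and $j$. We also prove that the regulator is injective on the span of the Beilinson elements of all levels.

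### 0.1. The regulator of a Beilinson element

We view $\mathbf Q^2$ as row vectors with basis $e_1,e_2$, and identify the line through $(a,b)$ with the cusp $-b/a$. Then $\mathrm{GL}_2(\mathbf Q)$ acts on the right on
$$W=\operatorname{Div}^0\mathbf P^1(\mathbf Q)\otimes\operatorname{Sym}^k\mathbf Q^2 .$$
Put $w_Q=\{0,\infty\}\otimes Q$. If $m$ has rows $\lambda,\mu$, then $w_Q|m=\{\lambda,\mu\}\otimes Q(\lambda,\mu)$.

Let $N\ge4$. Let $\mathbb M=W_{\Gamma_1(N)}$ be the space of modular symbols and $\mathbb S$ its cuspidal part [Me]. Put $\iota=\operatorname{diag}(-1,1)$, $\varepsilon=(-1)^j$ and $\xi^\varepsilon=\frac12(\xi+\varepsilon\,\xi|\iota)$. By Poincaré duality, Beilinson's regulator is a map
$$r:H^{k,j}(Y_1(N))\longrightarrow\mathbb M^\varepsilon_{\mathbf R}.$$
It is normalised in §3.1.

For $(u,v)$ of order $N$ in $(\mathbf Z/N)^2$, choose $g,g'\in\mathrm{SL}_2(\mathbf Z)$ such that the second column of $g$ and the first column of $g'$ are congruent to $(u,v)$. Put
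$$\xi(Q;u,v)=w_Q\,|\,g\operatorname{diag}(1,1/N),\qquad \xi^*(Q;u,v)=w_Q\,|\,g'.$$
The $\xi^*$ are the Manin symbols and the $\xi$ are their Fricke transforms. Each family spans $\mathbb M$.

Let $\Delta$ (resp. $\Delta^*$) be the set of integral matrices of positive determinant with bottom row $\equiv(0,1)$ (resp. first column $\equiv(1,0)$) modulo $N$. Summing $w|h$ over the $h\in\Delta/\Gamma_1(N)$ of determinant $n$ gives the Hecke operator $T_n$. In the same way $\Delta^*$ gives the dual operator $T_n^*$. Set $L(\mathbf T,s)=\sum T_nn^{-s}$ and $L(\mathbf T^*,s)=\sum T^*_nn^{-s}$. We write $z(Q;u,v)$ for the element attached to the multiples $u$ and $v$ of the universal point of order $N$.

**Theorem 1.** *Let $Q$ be a monomial of degree $k$.*

*(a) If $(u,v)$ has order $N$ and $z(Q;u,v)$ is admissible, then*
$$r\bigl(z(Q;u,v)\bigr)=N^{-j}\,L'(\mathbf T,-j)\,\xi(Q;u,v)^\varepsilon. \tag{2}$$

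*(b) Let $\alpha:(\mathbf Z/N)^2\to\mathbf C$ be supported on elements of order $N$, and put $\hat\alpha(u,v)=N^{-2}\sum\alpha(u',v')e^{2\pi i(uv'-vu')/N}$. If $z(Q;u,v)$ is admissible whenever $\hat\alpha(u,v)\neq0$, then*
$$\sum_{u,v}\hat\alpha(u,v)\,r\bigl(z(Q;u,v)\bigr)=\frac{j!\,(k+j+1)!}{(2\pi i)^{k+2j+2}}\lim_{s\to k+j+2}L(\mathbf T^*,s)\sum_{u,v}\alpha(u,v)\,\xi^*(Q;u,v)^\varepsilon. \tag{3}$$

*Remarks.* 1. Take $k=j=0$, let $\alpha$ be a product of two even non-trivial characters, and pair (3) with a newform. Up to the Fricke involution, this is [Br1, Théorème 4]. For $K_2$, a formula of type (2) is due to Kato [Ka, Theorem 2.6].

2. For other $(k,j)$, the pairing with cusp forms was computed by the Rankin–Selberg method in [Be2], [DS] and [Ge]. Integrals over Shokurov cycles were computed in [Br3]. Formulas (2) and (3) hold in the whole cohomology of the open curve, including its old and Eisenstein parts.

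### 0.2. The Manin relations

Formula (2) suggests that the Beilinson elements satisfy the relations of Manin symbols before the regulator is applied. The two-term relation is the anticommutativity of the cup product. The three-term relation is the following.

**Theorem 2.** *Let $x_1,x_2,x_3$ be torsion sections with $x_1+x_2+x_3=0$. The relation*
$$z(Q;x_1,x_2)+z\bigl(Q(-e_1-e_2,e_1);x_2,x_3\bigr)+z\bigl(Q(e_2,-e_1-e_2);x_3,x_1\bigr)=0 \tag{4}$$
*holds in motivic cohomology if $j\ge1$, or if no $x_i$ is zero. In the remaining case it holds modulo $\mathcal C$.*

For $k=j=0$ this goes back to Brunault [Br2] and Goncharov [Go]; see also [Br4], [BPPS], [SV] and [Xu]. The authors of [BPPS] ask for modular symbols with values in more general motivic cohomology groups. To our knowledge, (4) is new for every $(k,j)\ne(0,0)$.

### 0.3. The question of Schappacher and Scholl

Beilinson's construction uses auxiliary levels. Accordingly, let $\mathcal B(Y)\subset H^{k,j}(Y)$ be spanned by the traces, from all curves $Y(N')$ above $Y$, of all Beilinson elements and constant symbols. Let $\mathcal B^0(Y)$ be the subspace of classes without residues at the cusps, that is, of classes coming from a smooth compactification.

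Schappacher and Scholl [SS, 1.1.3] asked, for $K_2$, when the auxiliary level can be dispensed with. It cannot for $X_0(p)$ of positive genus.

**Theorem 3.** *The space $\mathcal B(Y_1(N))$ is spanned by the Beilinson elements and constant symbols attached to multiples of the universal point of order $N$. For $N\geq3$, the space $\mathcal B(Y(N))$ is spanned by those attached to $N$-torsion points.*

**Theorem 4.** *For every modular curve $Y$ and all $k,j\ge0$, the regulator is injective on $\mathcal B(Y)$. It induces an isomorphism from $\mathcal B^0(Y)\otimes\mathbf R$ onto the cuspidal part of Deligne cohomology. For $Y=Y_1(N)$ we have*
$$r\bigl(\mathcal B^0(Y_1(N))\bigr)=\mathcal L'(-j)\,\mathbb S^\varepsilon, \tag{5}$$
*where $\mathcal L(s)$ acts by $L(f,s)$ on the isotypic part of each newform $f$ of level dividing $N$.*

Thus $\mathcal B^0(Y_1(N))$ has the dimension and the regulator predicted by Beilinson, and all its elements come from level $N$. The works [Be1], [Be2], [SS], [DS] and [Ge] concern the image of the regulator after raising the level. They give no upper bound for the dimension of $\mathcal B^0$.

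The case $k=j=0$ contains [Br1, Théorème 5], which is the surjectivity below for prime $N$.

**Corollary 5.** *Let $K_N\subset K_2(X_1(N))\otimes\mathbf Q$ consist of the classes that are linear combinations of symbols of units of $Y_1(N)$. Then $\dim K_N$ is the genus of $X_1(N)$, and the regulator is an isomorphism on $K_N\otimes\mathbf R$.*

**Corollary 6.** *If $j\ge1$, then $\xi(Q;u,v)^\varepsilon\mapsto z(Q;u,v)$ is an isomorphism $\mathbb M^\varepsilon\to\mathcal B(Y_1(N))$, and $r$ induces an isomorphism $\mathcal B(Y_1(N))\otimes\mathbf R\cong\mathbb M_{\mathbf R}^\varepsilon$.*

### 0.4. Plan

Chapter 1 proves (4) for non-zero sections by a residue computation on $E^2$. Chapter 2 assembles the Beilinson elements into a modular symbol and proves Theorems 2 and 3. Chapter 3 writes the regulator as a sum over geodesics and proves the remaining statements.

# Chapter 1. Eisenstein classes and their products

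Let $E$ be an elliptic curve over a smooth $\mathbf Q$-scheme $S$. We use the stable symmetric monoidal $\infty$-categories of rational motives and their six operations [CD].

Since $\Lambda^2\mathcal H$ is invertible and $\Lambda^3\mathcal H=0$, there is a tensor functor from representations of $\mathrm{GL}_2$ to the homotopy category of motives over $S$, sending the standard representation to $\mathcal H$. Exact sequences of representations therefore give split exact sequences of motives.

## 1.1 The polylogarithm, after Beilinson and Levin

We recall the construction of [BL] and [HK], in a dual form suited to products.

Let $\pi:A\to S$ be an abelian scheme. By [AHP], $\Lambda=\pi_*\mathbf Q$ is the free commutative algebra on $\mathcal H_A^\vee[-1]$. The tautological point and the zero section give two augmentations $\pi^*\Lambda\to\mathbf Q$. Using one on each side, put
$$\mathcal O_A=\mathbf Q\otimes_{\pi^*\Lambda}\mathbf Q .$$
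This is the colimit of the duals of the logarithm motives of [HK]. It has the following properties.

- **(a)** It is compatible with base change, and $\mathcal O_{A\times B}=\mathcal O_A\boxtimes\mathcal O_B$. A homomorphism $f:A\to B$ gives a map $f^*\mathcal O_B\to\mathcal O_A$, which is an isomorphism if $f$ is an isogeny.
- **(b)** We have $0^*\mathcal O_A=\mathcal P_A:=\bigoplus_n\operatorname{Sym}^n\mathcal H_A^\vee$. Applying (a) to multiplication by an integer identifies $x^*\mathcal O_A$ with $\mathcal P_A$ for every torsion section $x$.
- **(c)** Inserting the zero augmentation gives a coaction $\mathcal O_A\to\mathbf Q\otimes_{\pi^*\Lambda}\mathbf Q\otimes_{\pi^*\Lambda}\mathbf Q=\mathcal O_A\otimes\mathcal P_A$. Its part of degree one is an action of $\mathcal H_A$ by commuting derivations. On the fibres in (b) it is the differentiation of polynomials.
- **(d)** By the projection formula, $\pi_*\mathcal O_A=\Lambda\otimes_\Lambda\mathbf Q=\mathbf Q$.

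Let $T$ be an $A$-scheme, smooth over $S$, and let $M$ be a motive over $S$. Put $\mathbb H^i(T,M)=\operatorname{Hom}_T(\mathcal O_A,M[i])$. These groups have Gysin sequences and external products. By (c) they carry an operator $\partial:\mathbb H^i(T,M)\to\mathbb H^i(T,M\otimes\mathcal H_A^\vee)$, which commutes with residues.

For a torsion section we have
$$\mathbb H^i(S,M)=\prod_nH^i_{\mathcal M}(S,M\otimes\operatorname{Sym}^n\mathcal H_A).$$
Here the duality is normalised so that evaluation at $\lambda$ corresponds to $\exp\lambda$. Then $\partial$ is multiplication by the identity element of $\mathcal H_A^\vee\otimes\mathcal H_A$.

Let $p:U=E-0\to S$, and let $\mathcal P^+=\mathcal P_E/\mathbf Q$. Localisation and (d) give $p_!\mathcal O_E[1]=\mathcal P^+$. Since $p^!=p^*(1)[2]$, adjunction and the Künneth formula give
$$\mathbb H^1(U,M(1))=\operatorname{Hom}(\mathcal P^+,M),\qquad \mathbb H^2(U\times_SU,M(2))=\operatorname{Hom}(\mathcal P^+\otimes\mathcal P^+,M). \tag{1.1}$$
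The residue at $0$ is composition with the split surjection $\mathcal P_E\to\mathcal P^+$. Hence *the residue is injective on the first group, and the iterated residue is injective on the second.*

The *polylogarithm* is the class $\mathrm{pol}\in\mathbb H^1(U,\mathcal H^\vee(1))$ whose residue is the projection $\partial(1):\mathcal P_E\to\mathcal H^\vee$. The class $\partial\,\mathrm{pol}$ is symmetric in its two factors $\mathcal H^\vee$, because its residue is. The Koszul sequence
$$0\to\operatorname{Sym}\mathcal H\to\mathcal H^\vee\otimes\operatorname{Sym}\mathcal H\to\Lambda^2\mathcal H^\vee\otimes\operatorname{Sym}\mathcal H$$
is split exact. So for each nowhere zero torsion section $x$ there is a unique $\mathrm{Eis}(x)=(\mathrm{Eis}^n(x))_{n\ge0}$ such that
$$x^*\mathrm{pol}=\partial\,\mathrm{Eis}(x). \tag{1.2}$$

The trace of $\mathrm{pol}$ under an isogeny $f:E\to E'$ has the same residue as the polylogarithm of $E'$, so the two are equal. After an étale base change we obtain, for $x'\neq0$ and any integer $c\neq0$,
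$$\mathrm{Eis}^n(x')=\sum_{f(x)=x'}f_*\mathrm{Eis}^n(x),\qquad\text{in particular}\quad \mathrm{Eis}^n(x')=c^n\sum_{cx=x'}\mathrm{Eis}^n(x). \tag{1.3}$$

## 1.2 The three-term relation

Let $A\subset E^3$ be the kernel of the sum map. For $i\in\mathbf Z/3$, let $p_i:A\to E^2$ be the isomorphism given by the coordinates $i$ and $i+1$.

**Proposition 7.** *Let $x=(x_1,x_2,x_3)$ be a torsion section of $A$ with every $x_i$ nowhere zero. Then*
$$\sum_{i}(p_i^{-1})_*\bigl(\mathrm{Eis}(x_i)\cup\mathrm{Eis}(x_{i+1})\bigr)=0\quad\text{in }\prod_nH^2_{\mathcal M}(S,\operatorname{Sym}^n\mathcal H_A(2)).$$

*Proof.* Let $E_i\subset A$ be the elliptic curve on which the $i$-th coordinate vanishes. Let $\mathcal H_i\subset\mathcal H_A$ be its motive, $\mathrm{pol}_i$ its polylogarithm, and $\partial_i$ the component of $\partial$ along $\mathcal H_i$. Put $M=\mathcal H_1^\vee\otimes\mathcal H_2^\vee\otimes\mathcal H_3^\vee$. Using $A=E_i\times E_{i+1}$, define
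$$\Theta_i=\partial_{i+2}(\mathrm{pol}_i\boxtimes\mathrm{pol}_{i+1})\in\mathbb H^2(A-E_i-E_{i+1},M(2)).$$
Let $\Theta=\sum\Theta_i$, a class on the complement of the three curves.

We compute its residue along $E_i-0$. Let $\mathrm{pol}_i'$ be the composite of $\mathrm{pol}_i$ with $\mathcal O_A|_{E_i}\to\mathcal O_{E_i}$.

- The residue of $\Theta_{i-1}$ is $\partial_{i+1}\partial_{i-1}\mathrm{pol}'_i$.
- The residue of $\Theta_i$ is $-\partial_{i-1}\partial_{i+1}\mathrm{pol}'_i$. The sign arises because the residue is taken in the second factor.
- The class $\Theta_{i+1}$ is regular along $E_i-0$.

The operators $\partial_i$ commute, so the total residue is zero. Hence $\Theta$ extends to a class $\tilde\Theta$ on $A-0$. The restriction of $\tilde\Theta$ to $A-E_1-E_2\cong U\times_SU$ has zero iterated residue, so it vanishes by (1.1). Therefore $\Theta=0$.

Now pull back by $x$. In the decomposition $A=E_i\times E_{i+1}$, the components of $x$ correspond to $x_{i+1}$ and $x_i$. By (1.2) and anticommutativity,
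$$x^*\Theta_i=-\partial_1\partial_2\partial_3\,(p_i^{-1})_*\bigl(\mathrm{Eis}(x_i)\cup\mathrm{Eis}(x_{i+1})\bigr).$$
The map $\partial_1\partial_2\partial_3:\operatorname{Sym}\mathcal H_A\to M\otimes\operatorname{Sym}\mathcal H_A$ comes from an injective map of representations, since a polynomial ring is a domain. It is therefore split injective, and the proposition follows. □

Apply the linear map $\operatorname{Sym}\mathcal H_A\to\operatorname{Sym}^k\mathcal H(j)$ that sends $\exp(\lambda,\mu,-\lambda-\mu)$ to $P(\lambda,\mu)$. This gives (4) when no $x_i$ is zero.

## 1.3 The Betti realisation

We use the realisation functor of [Ay]. For $\tau$ in the upper half-plane $\mathfrak H$, write $E_\tau=\mathbf R^2/\mathbf Z^2$, with complex coordinate $x_\tau=x_1\tau+x_2$. Put $x\wedge\nu=x_1\nu_2-x_2\nu_1$.

**Lemma 8.** *For $x\ne0$, the Betti class of $\mathrm{Eis}^n(x)$ is represented by*
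$$\omega^n_x=-\frac{n+1}{(2\pi i)^{n+1}}\sum_{\nu\in\mathbf Z^2-0}\frac{e^{2\pi i\,x\wedge\nu}}{\nu_\tau^{\,n+2}}\,(e_1-\tau e_2)^n\,d\tau ,$$
*with Kronecker summation if $n=0$. Moreover $\mathrm{Eis}^0(x)=g_x$.*

*Proof.* The fibre of $\mathcal O_E$ at $x$ realises to the polynomial functions on $x+\mathbf Z^2$; we fix the sign in (b) accordingly. Its dual is the trivial bundle $\mathbf C[[e_1,e_2]]$ with connection $d-(e_1dx_1+e_2dx_2)$. Consider Levin's current [Le]
$$\Psi=\sum_{\nu\ne0}e^{2\pi i\,x\wedge\nu}\Bigl(\frac{\tau\,dx_1+dx_2}{D_\nu}+\frac{d\tau}{D_\nu^2}\Bigr),\qquad D_\nu=2\pi i\,\nu_\tau-(e_1-\tau e_2).$$
It is $\mathrm{SL}_2(\mathbf Z)$-invariant and smooth for $x\ne0$. Term by term, one checks that its covariant derivative is $(\delta_0-1)\,dx_1\wedge dx_2$.

So for $h=h_1e_1+h_2e_2$, the form $-2\pi i(h\Psi+h_2dx_1-h_1dx_2)$ is closed on $U$ and has residue $h$. Since (1.1) also holds in the realisation, these forms represent $\mathrm{pol}$. Their restriction to a torsion section $x$ is $h\sum_n\omega_x^n$, which proves the first assertion.

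Kronecker's second limit formula gives $\omega^0_x=d\log g_x$, so $\mathrm{Eis}^0(x)-g_x$ is a constant. By $\mathrm{GL}_2(\hat{\mathbf Z})$-equivariance it is an element $c_N\in\mathbf Q^\times\otimes\mathbf Q$ depending only on the order $N$ of $x$. Siegel units also satisfy (1.3), by [KL]. An isogeny of prime degree $p\mid N$ whose kernel meets $\langle x\rangle$ trivially then gives $c_N=p\,c_N$. Hence $c_N=0$. □

# Chapter 2. Descent to level $N$

Let $Y_\infty=\varprojlim Y(N)$. Its torsion sections are indexed by $(\mathbf Q/\mathbf Z)^2$. Let $\mathcal B_\infty\subset H^{k,j}(Y_\infty)$ be spanned by the Beilinson elements and by $\mathcal C$. For the modular curve $Y_K$ attached to $K\subset\mathrm{GL}_2(\hat{\mathbf Z})$ we have $\mathcal B(Y_K)=\mathcal B_\infty^K$.

## 2.1 Distributions

Let $\mathcal S_1$ and $\mathcal S$ be the spaces of locally constant, compactly supported rational functions on $\mathbf A_f^2$ and $M_2(\mathbf A_f)$. Splitting a matrix into its rows gives $\mathcal S=\mathcal S_1\otimes\mathcal S_1$. Let $\varphi_{x,y}$ be the characteristic function of the matrices with rows in $x+\hat{\mathbf Z}^2$ and $y+\hat{\mathbf Z}^2$. Put $(g\varphi)(m)=\varphi(g^{-1}m)$.

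By (1.3), the rule $1_{c(x+\hat{\mathbf Z}^2)}\mapsto c^n\mathrm{Eis}^n(x)$, for $c\in\mathbf Q^\times$ and $x\ne0$, defines a linear map $\mathrm{Eis}^n$ on the functions in $\mathcal S_1$ that vanish at $0$.

For $n\ge1$ this map has a unique extension to $\mathcal S_1$ with the same homogeneity, namely
$$\mathrm{Eis}^n(\psi)=(1-2^n)^{-1}\,\mathrm{Eis}^n\bigl(\psi-\psi(\cdot/2)\bigr).$$
This defines $\mathrm{Eis}^n(0)$.

For $n=0$, the product of the $g_x$ over the non-zero $c$-torsion points is a unit on the affine $j$-line, so it lies in $\mathbf Q^\times\otimes\mathbf Q$. The convention $\mathrm{Eis}^0(0)=0$ therefore extends $\mathrm{Eis}^0$ to $\mathcal S_1$ modulo rational constants.

We thus obtain $z(Q;\varphi)\in\mathcal B_\infty/\mathcal C$ for all $\varphi\in\mathcal S$, with $z(Q;\varphi_{x,y})=z(Q;x,y)$. Note also that, by (1.3), $\mathcal B_\infty$ is stable under the Hecke action of $\mathrm{GL}_2(\mathbf A_f)$.

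## 2.2 A modular symbol

For $k=j=0$, the following statement is essentially that of [BPPS].

**Proposition 9.** *There is a linear map $z:W\otimes\mathcal S\to\mathcal B_\infty/\mathcal C$ such that $z(w_Q\otimes\varphi)=z(Q;\varphi)$ and*
$$z(w\otimes g\varphi)=(\det g)^j\,z(w|g\otimes\varphi)\qquad(g\in\mathrm{GL}_2(\mathbf Q)). \tag{2.1}$$

*Proof.* Regard $P=Q\det^j$ as a function of the matrix with rows $\lambda,\mu$, and write $z(P,\varphi)=z(Q;\varphi)$. For distinct lines $\alpha,\beta$ of $\mathbf Q^2$, choose $g$ whose rows span them, and put
$$z_{\alpha\beta}(P,\varphi)=z(P\circ g^{-1},g\varphi).$$
This does not depend on $g$, by the homogeneity of the $\mathrm{Eis}^n$. It is antisymmetric in $\alpha,\beta$. It remains to show that $\delta_{\alpha\beta\gamma}=z_{\alpha\beta}+z_{\beta\gamma}+z_{\gamma\alpha}$ vanishes for distinct $\alpha,\beta,\gamma$.

Let $D_\alpha=\{m:\alpha m=0\}\subset M_2(\mathbf A_f)$. Two such sets meet only at $0$. By §1.2, $\delta_{\alpha\beta\gamma}$ kills the functions supported outside $D_\alpha\cup D_\beta\cup D_\gamma$ when the lines are those through $(1,0)$, $(0,1)$ and $(1,1)$. The same then holds for all triples, since $\mathrm{GL}_2(\mathbf Q)$ is triply transitive on lines.

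*Vanishing away from the zero matrix.* Denote the line through $(1,t)$ by $t$, and the line through $(0,1)$ by $\infty$. Fix $\psi\in\mathcal S_1$ with $\psi(0)=0$, and put
$$d_{t,t'}(P)=\delta_{\infty,t,t'}\bigl(P,\psi\otimes1_{n\hat{\mathbf Z}^2}\bigr).$$
For sufficiently divisible $n$, the support of this function avoids $D_t$ and $D_{t'}$, so the value does not depend on $n$. For the same reason $\delta_{0,1,2}$ kills the function. Hence $d_{0,2}=d_{0,1}+d_{1,2}$.

Put $d=d_{0,1}$. Equivariance under $\operatorname{diag}(1,2)$ and $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ turns this identity into
$$d\bigl(P(\lambda,\mu/2)\bigr)=d(P)+d\bigl(P(\lambda-\mu,\mu)\bigr).$$
If $P$ has degree $b$ in $\mu$, then $(2^{-b}-2)\,d(P)$ is a sum of values of $d$ on polynomials of higher degree in $\mu$. By descending induction, $d=0$.

Any function supported outside $D_0\cup D_1$ is the sum of some $\psi\otimes1_{n\hat{\mathbf Z}^2}$ and a function that also avoids $D_\infty$. So $\delta_{\infty,0,1}$ kills it. By symmetry, $\delta_{\infty,0,1}$ is supported at the zero matrix.

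*Vanishing at the zero matrix.* We now have $\delta_{\infty,0,1}(P,\varphi)=\varphi(0)\,\delta(P)$. Invariance under scalars gives $c^{k+2j}\delta=\delta$, so $\delta=0$ unless $k=j=0$. In that case take $\varphi=1_{M_2(\hat{\mathbf Z})}$. All three terms vanish, because $\mathrm{Eis}^0(0)=0$. □

Applied to $\varphi_{x_1,x_2}$, the proposition completes the proof of Theorem 2.

## 2.3 Invariant test functions

Let $(N_1,N_2)$ be $(1,N)$ or $(N,N)$. Let $J\subset M_2(\hat{\mathbf Z})$ be the right ideal of matrices whose $i$-th row is divisible by $N_i$. Then $K=\mathrm{GL}_2(\hat{\mathbf Z})\cap(1+J)$ is the group of $Y_1(N)$ or of $Y(N)$ respectively.

Consider matrices with columns $m_1,m_2\in\mathbf A_f^n$, where $n=1$ or $2$. For a lattice $L\subset\mathbf Q^n$, let $[L;c_1,c_2]$ be the characteristic function of the set defined by $m_i\in c_i+L\otimes\hat{\mathbf Z}$ for $i=1,2$.

**Lemma 10.** *The right $K$-invariant test functions are spanned by the $[L;c_1,c_2]$ with $N_ic_i\in L$.*

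*Proof.* An invariant function is a function on $F^2$, where $F=L_1/L_0$ is a quotient of two lattices. For $m\in F^2$, let $B(m)\subset F$ be generated by $N_1m_1$ and $N_2m_2$. Then $m(1+J)=m+B(m)^2$, and the characteristic function of this set has the required form.

Let $m'=m\gamma$ with $\gamma\in1+J$. Then $B(m')\subset B(m)$. Suppose equality holds, so that $m=m'\gamma'$ with $\gamma'\in1+J$. Work in a sufficiently large finite quotient $R$ of $M_2(\hat{\mathbf Z})$. We have $\gamma R+(1-\gamma\gamma')R=R$. A finite ring has stable range one [Ba], so $\gamma+(1-\gamma\gamma')t$ is a unit for some $t\in R$. This unit lies in $1+J$ and sends $m$ to $m'$. Thus $m'\in mK$.

Hence $m(1+J)$ is the union of the orbit $mK$ and of orbits with smaller $B$. Induction on the order of $B(m)$ finishes the proof. □

*Proof of Theorem 3.* By averaging over $K$, every element of $\mathcal B_\infty^K$ is congruent modulo $\mathcal C$ to a combination of classes $z(w_Q\otimes\varphi)$ with $\varphi\in\mathcal S^K$. By Lemma 10 we may take $\varphi=g\varphi_{x,y}$, where $g\in\mathrm{GL}_2(\mathbf Q)$ and $x,y$ lie in $C=N_1^{-1}\mathbf Z/\mathbf Z\times N_2^{-1}\mathbf Z/\mathbf Z$.

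Manin's continued fraction argument gives $w_Q|g=\sum_i w_{Q_i}|g_i$ with $g_i\in\mathrm{SL}_2(\mathbf Z)$. By (2.1),
$$z(w_Q\otimes g\varphi_{x,y})=(\det g)^j\sum_iz(Q_i;g_i\varphi_{x,y}).$$
Each $g_i\varphi_{x,y}$ is a function $\varphi_{x',y'}$ with $x',y'\in C$.

The remaining term lies in $\mathcal C^K$. For $j=0$, the space $\mathcal C$ is an equivariant quotient of $\mathbf Q^\times\otimes\mathcal S_1$; when $k=0$ this uses that $K_2(\mathbf Q)$ is torsion. Lemma 10 with $n=1$ shows that $\mathcal C^K$ is spanned by the $c\cup\mathrm{Eis}^k(x)$ with $x\in C$. □

# Chapter 3. Computation of the regulator

## 3.1 Formulas for Eisenstein series

We have $Y_K(\mathbf C)=\mathrm{SL}_2(\mathbf Z)\backslash(\mathfrak H\times\mathrm{GL}_2(\hat{\mathbf Z})/K)$. At $(\tau,h)$ the section $x$ is the point $xh^{-1}\in E_\tau$. Poincaré duality identifies $H^1(Y_K(\mathbf C),\operatorname{Sym}^k\mathcal H)$ with
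$$\mathbb M_K=W\otimes_{\mathrm{SL}_2(\mathbf Z)}\mathbf Q[\mathrm{GL}_2(\hat{\mathbf Z})/K].$$
We normalise it so that $\{0,\infty\}$ corresponds to the current $d\,1_{\arg\tau>\pi/2}$.

Trivialise $\Lambda^2\mathcal H$ by $e_1\wedge e_2$. The Deligne cohomology group that receives $H^{k,j}(Y_K)$ is then $2\pi i\,\mathbb M_{K,\mathbf R}^\varepsilon$, where $\iota$ acts by $w\otimes h\mapsto w|\iota\otimes\iota h$. The map $r$ is the regulator divided by $2\pi i$. Until §3.4 we work on the component $h=1$.

Put $\|\lambda\|^2=|\lambda_\tau|^2/\operatorname{Im}\tau$ and $d^c=-i(\partial-\bar\partial)$; from now on $\partial$ is the holomorphic differential on $\mathfrak H$. For large $\operatorname{Re}s$, let
$$G^n_x(s)=\frac1{n!}\sum_{0\ne\lambda\in x+\mathbf Z^2}\lambda^n\,\|\lambda\|^{-2s}.$$
This Epstein series has a meromorphic continuation. Put $\nabla=e_1\,\partial/\partial\nu_2-e_2\,\partial/\partial\nu_1$. For $\operatorname{Re}s<n/2$, Poisson summation gives
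$$G_x^n(s)=\frac{c(s)}{n!}\sum_{\nu\ne0}e^{2\pi i\,x\wedge\nu}\Bigl(\frac{-\nabla}{2\pi i}\Bigr)^n\|\nu\|^{2s-2},\qquad c(s)=\pi^{2s-1}\frac{\Gamma(1-s)}{\Gamma(s)}. \tag{3.1}$$
We have $G^0_0(0)=-1$. In all other cases $G^n_x(s)=-2sF^n_x+O(s^2)$, where $F^n_x$ is real.

The function $F^n_x$ represents the regulator of $\mathrm{Eis}^n(x)$. For $n=0$ this is Kronecker's formula $F^0_x=\log|g_x|$. For $n\ge1$, the regulator is given by an equivariant real function $F$ with $dF=\operatorname{Re}\omega$, where $\omega$ is the holomorphic modular form representing the Betti class [DS, (2.5)]. Such an $F$ is unique, because $\operatorname{Sym}^n$ has no invariants. Formula (3.1) gives $2\partial F^n_x=\omega^n_x$, so Lemma 8 applies. The case $x=0$ follows by homogeneity.

Let $\langle\ \rangle$ denote the contraction (1), and put
$$\eta_s=\bigl\langle G^{a+j}_x(s)\otimes d^cG^{b+j}_y(s)-d^cG^{a+j}_x(s)\otimes G^{b+j}_y(s)\bigr\rangle .$$
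For an admissible element, the formula for the cup product in Deligne cohomology [DS, (2.5)] gives
$$r\bigl(z(Q;x,y)\bigr)=\lim_{s\to0}\frac{[\eta_s]}{8\pi s^2}. \tag{3.2}$$

## 3.2 A sum over geodesics

Let $\varphi\in\mathcal S\otimes\mathbf C$ be right invariant under a congruence subgroup $\Gamma$. For any integer $j$ and large $\operatorname{Re}s$, put
$$\zeta_j(w\otimes\varphi,s)=\sum_{m\in\mathrm{GL}_2(\mathbf Q)/\Gamma}\varphi(m)\,(\det m)^j\,|\det m|^{-2s}\;w|m\ \in W_\Gamma\otimes\mathbf C.$$
This is a cohomological form of the zeta integral of Godement and Jacquet [GJ]. It satisfies
$$\zeta_j(w\otimes g\varphi,s)=(\det g)^j\,|\det g|^{-2s}\,\zeta_j(w|g\otimes\varphi,s). \tag{3.3}$$

Let $\hat\varphi$ be the Fourier transform for the pairing $\det(m+m')-\det m-\det m'$. It is normalised by
$$\hat\varphi_{x,y}(\lambda,\mu)=e^{2\pi i(x\wedge\mu-y\wedge\lambda)}\,1_{M_2(\hat{\mathbf Z})}(\lambda,\mu).$$
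With $g^*=g/\det g$, we have
$$\widehat{g\varphi}=(\det g)^{-2}\,g^*\hat\varphi. \tag{3.4}$$
Finally, put $j'=-k-j-2$ and $\beta(s)=\int_0^\pi\sin^{2s}\theta\,d\theta$.

**Proposition 11.** *For $j\ge0$, the form $\eta_s$ is closed and*
$$[\eta_s]=2s\,\beta(s)\,\zeta_j(w_Q\otimes\varphi_{x,y},s). \tag{3.5}$$
*The series $\zeta_j$ and $\zeta_{j'}$ have meromorphic continuations, and*
$$\zeta_j(w\otimes\varphi,s)=\gamma(s)\,\zeta_{j'}(w\otimes\hat\varphi,-s),\qquad \gamma(s)=\frac{2\,j!\,(k+j+1)!}{(2\pi i)^{k+2j+2}}\,s+O(s^2), \tag{3.6}$$
*where the scalar function $\gamma$ depends only on $k$ and $j$.*

*Proof.* The argument resembles that for the hyperbolic Eisenstein series of Kudla and Millson [KM].

*One term.* Let $m$ be a real matrix with non-zero rows $\lambda,\mu$ and determinant $D$. Let $\theta\in[-\pi/2,\pi/2)$ be the argument of $\lambda_\tau/\mu_\tau$ modulo $\pi$. Then $|D|=\|\lambda\|\|\mu\|\,|\sin\theta|$, and
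$$\kappa_t:=\|\lambda\|^{-2t}d^c\|\mu\|^{-2t}-\|\mu\|^{-2t}d^c\|\lambda\|^{-2t}=2t\,(\|\lambda\|\|\mu\|)^{-2t}\,d\theta.$$
For large $\operatorname{Re}t$ put
$$\rho_t=2t\,(\|\lambda\|\|\mu\|)^{-2t}\,\theta\int_0^1\Bigl(\frac{\sin u\theta}{\sin\theta}\Bigr)^{2t}du .$$
For $D\ne0$ this equals $2t|D|^{-2t}\int_0^\theta|\sin u|^{2t}du$. Where $\cos\theta\ne0$, it is smooth in $(m,\tau)$, even at $D=0$, and it is a primitive of $\kappa_t$.

The locus $\cos\theta=0$ is empty if $D=0$. Otherwise it is the geodesic $\{\lambda,\mu\}$, and the two branches of $\rho_t$ extend smoothly across it and differ by $2t\beta(t)|D|^{-2t}$.

Let $\mathsf P$ be a differential operator in $m$ with constant coefficients. It follows that, as currents on $\mathfrak H$,
$$\mathsf P\kappa_t=d(\mathsf P\rho_t)+2t\beta(t)\;\mathsf P(|D|^{-2t})\;\{\lambda,\mu\}. \tag{3.7}$$
Here $\mathsf P\rho_t$ is computed off the geodesic, and the last term is omitted if $D=0$.

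By homogeneity, $\mathsf P\rho_t$ and $\mathsf P\kappa_t$ are $O((\|\lambda\|\|\mu\|)^{-2\operatorname{Re}t})$ on lattice points, locally uniformly in $\tau$. On the geodesic we have $|D|=\|\lambda\|\|\mu\|$. So (3.7) may be summed over a lattice, with polynomial weights, when $\operatorname{Re}t$ is large. In the sums below the terms in $\rho_t$ add up to a $\Gamma$-equivariant function, so they do not affect the cohomology class.

*First expansion.* For large $\operatorname{Re}s$ we have $\eta_s=\sum\varphi_{x,y}(m)P(m)\kappa_s(m)$. Taking $\mathsf P=1$ in (3.7) gives (3.5). This identity also continues $\zeta_j$.

*Second expansion.* For very negative $\operatorname{Re}s$, (3.1) gives
$$\eta_s=\frac{c(s)^2}{(-2\pi i)^{k+2j}}\sum_{\nu,\nu'\ne0}e^{2\pi i(x\wedge\nu+y\wedge\nu')}\,P(\nabla,\nabla')\,\kappa_{1-s}(\nu,\nu').$$
Now $D=\nu\wedge\nu'$. The operator $\nabla\wedge\nabla'$ is Cayley's operator, which sends $D^e$ to $e(e+1)D^{e-1}$. Moreover $\nabla D=-\nu'$ and $\nabla'D=\nu$. Both $\nabla$ and $\nabla'$ kill $\nu$ and $\nu'$ in the symmetric algebra. Hence
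$$P(\nabla,\nabla')|D|^e=b(e)\,|D|^eD^{-k-j}\,Q(-\nu',\nu),\qquad b(e)=\prod_{i=0}^{k+j-1}(e-i)\prod_{i=0}^{j-1}(e+1-i).$$

Apply (3.7) with $e=2s-2$ and substitute $(\lambda,\mu)=(-\nu',\nu)$, which reverses the geodesic. Comparison with (3.5) gives (3.6) for $w_Q\otimes\varphi_{x,y}$, with
$$\gamma(s)=-\frac{c(s)^2\,(1-s)\,\beta(1-s)\,b(2s-2)}{s\,\beta(s)\,(-2\pi i)^{k+2j}}.$$
The expansion at $0$ follows from $c(s)\sim s/\pi$, $\beta(0)=\pi$, $\beta(1)=\pi/2$ and $b(-2)=(-1)^kj!\,(k+j+1)!$.

By (3.3) and (3.4), the two sides of (3.6) transform in the same way under $\mathrm{GL}_2(\mathbf Q)$. We may also shrink $\Gamma$, since the transfer is injective. So (3.6) holds for all $w\otimes\varphi$. □

We always have $\eta_s=O(s)$, so $\zeta_j$ is holomorphic at $0$ for $j\geq 0$. For an admissible element, (3.2) and (3.5) give
$$\zeta_j(w_Q\otimes\varphi_{x,y},s)=4s\cdot r\bigl(z(Q;x,y)\bigr)+O(s^2). \tag{3.8}$$
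For $j=0$ and $(k,y)\neq(0,0)$, the value $G_0^0(0)=-1$ gives the first of the following formulas. The second is the cup product formula.
$$\zeta_0(w_{e_2^k}\otimes\varphi_{0,y},0)=\frac{k!}{\pi}[d^cF^k_y],\qquad r\bigl(c\cup\mathrm{Eis}^k(y)\bigr)=\frac{\log|c|}{2\pi}[d^cF^k_y]. \tag{3.9}$$

## 3.3 The explicit formulas

*Proof of Theorem 1.* Take $\Gamma=\Gamma_1(N)$, $x=(0,u/N)$ and $y=(0,v/N)$.

(a) The matrices of positive determinant in the support of $\varphi_{x,y}$ form the set $g\operatorname{diag}(1,1/N)\Delta$. Those of negative determinant are obtained from them by right multiplication by $\iota$. Hence
$$\zeta_j(w_Q\otimes\varphi_{x,y},s)=2N^{2s-j}\,L(\mathbf T,2s-j)\,\xi(Q;u,v)^\varepsilon.$$
By (3.8) this vanishes at $s=0$, and its derivative there gives (2).

(b) Let $\varphi=\sum\hat\alpha(u,v)\varphi_{x,y}$. Then $\hat\varphi$ is supported on integral matrices, where it is the value of $\alpha$ on the first column. The matrices of positive determinant with first column $\equiv(u,v)$ form $g'\Delta^*$. Right multiplication by $-\iota$ gives those of negative determinant. Hence
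$$\zeta_{j'}(w_Q\otimes\hat\varphi,-s)=2L(\mathbf T^*,k+j+2-2s)\sum\alpha(u,v)\,\xi^*(Q;u,v)^\varepsilon .$$
Now (3) follows from (3.6) and (3.8). □

*Remark 12.* If $(u,v)$ has order $d\mid N$, the proof of (a) shows that the regulator of an admissible element is the transfer to level $N$ of the right side of (2), formed at level $d$.

## 3.4 Injectivity

Let $K$ be the group of $Y(N)$, with $N\geq 3$. To treat all components at once, we now write $\zeta_j(w\otimes\varphi,s)\in\mathbb M_{K,\mathbf C}$ for
$$\sum_h\zeta_j\bigl(w\otimes\varphi(\cdot\,h),s\bigr)\otimes h,$$
where $\Gamma=\Gamma(N)$ and $h$ runs over $\mathrm{SL}_2(\mathbf Z/N)\backslash\mathrm{GL}_2(\mathbf Z/N)$. Formulas (3.3), (3.8) and (3.9) remain valid. Formula (3.6) holds up to the automorphism $w\otimes h\mapsto w\otimes h/\det h$ of $\mathbb M_K$.

For any integer $j$, let $\mathcal M_j$ be the quotient of $W\otimes\mathcal S^K\otimes\mathbf C$ by the relations $w\otimes g\varphi-(\det g)^jw|g\otimes\varphi$. By (3.4), the Fourier transform gives an isomorphism $\mathcal M_j\cong\mathcal M_{j'}$. Put $\varepsilon'=(-1)^{j'}$. The rule $w\otimes h\mapsto w\otimes1_{h+NM_2(\hat{\mathbf Z})}$ factors through a map
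$$\sigma:\mathbb M^{\varepsilon'}_{K,\mathbf C}\to\mathcal M_{j'}.$$

**Lemma 13.** *If $j'\le-k-2$, then $\sigma$ is surjective.*

*Proof.* Say that $[L;c_1,c_2]$ has *type* $(d_1,d_2)$ if $c_1,c_2$ define an injection $\mathbf Z/d_1\times\mathbf Z/d_2\to\mathbf Q^2/L$. For $d_1,d_2\mid N$, let $\mathcal M(d_1,d_2)\subset\mathcal M_{j'}$ be spanned by the $w\otimes\varphi$ with $\varphi$ of this type.

The image of $\sigma$ is $\mathcal M(N,N)$, which is stable under right translation by $\mathrm{GL}_2(\hat{\mathbf Z})$. By elementary divisors, each generator in Lemma 10 has a right translate that has a type. It therefore suffices to prove that
$$\mathcal M(d_1,d_2)\subset\mathcal M(d_1,pd_2)$$
when $p$ is prime, $pd_2\mid N$, and either $p\mid d_1$ or $p\nmid d_1d_2$. Indeed, these steps and their mirror images lead from any type to $(N,N)$. They are versions of Kato's norm relations [Ka, §2].

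Moving $L$ to $\mathbf Z^2$ shows that $\mathcal M(d_1,d_2)$ is a quotient of the modular symbols of the curve $Y(d_1,d_2)$ of [Ka]. Passing to a sublattice of index $p$ contributes a factor $p^{j'}$.

*Case $p\mid d_1$.* Put $L'=pL+\mathbf Z\,d_1c_1$, of index $p$ in $L$, and split $[L;c_1,c_2]$ into functions $[L';c_1',c_2']$. Such a term has type $(d_1,pd_2)$ if $d_2c_2'\notin L'$. When $p\mid d_2$, all terms are of this kind. Otherwise $p$ terms of type $(d_1,d_2)$ remain, and they give the operator $U_p$. In that case the image of $1-p^{j'}U_p$ lies in $\mathcal M(d_1,pd_2)$.

*Case $p\nmid d_1d_2$.* Choose $c_1$ with $d_1c_1\in pL$. In the first column, use the identity
$$1_{c_1+L}-\sum_{[L:L']=p}1_{c_1+L'}+p\,1_{c_1+pL}=0.$$
In the second column, split $c_2+L$ into cosets of $L'$ or of $pL$. Every term has type $(d_1,d_2)$ or $(d_1,pd_2)$. Collecting the former shows that the image of $1-p^{j'}T_p+p^{k+1+2j'}\langle p\rangle$ lies in $\mathcal M(d_1,pd_2)$.

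The eigenvalues of these Euler factors on modular symbols of weight $k+2$ are products of numbers $1-\alpha p^{j'}$ with $|\alpha|\le p^{k+1}$. They are non-zero, since $j'\le-k-2$. So both operators are invertible. □

**Proposition 14.** *The kernel of the linear extension of $r$ to $\mathcal B(Y(N))\otimes\mathbf C$ is contained in $\mathcal C\otimes\mathbf C$.*

*Proof.* Let $\mathfrak b$ be in the kernel. By Theorem 3, $\mathfrak b$ is a combination of admissible elements and constant symbols of level $N$. Let $\Phi$ be the corresponding combination of the admissible $w_Q\otimes\varphi_{x,y}$. By (3.8) and (3.9), there is $\Phi_1$ such that
$$\zeta_j(\Phi+s\Phi_1,s)=O(s^2).$$

Let $I\subset W\otimes\mathcal S^K\otimes\mathbf C$ consist of the elements whose Fourier transform is a combination of the $w\otimes1_{h+NM_2(\hat{\mathbf Z})}$, with $h\in\mathrm{GL}_2(\mathbf Z/N)$. By Lemma 13, $I$ surjects onto $\mathcal M_j$. Write $\Phi=\Psi+R$, where $\Psi\in I$ and $R$ is a combination of defining relations of $\mathcal M_j$.

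By (3.3), $\zeta_j(R,s)=s\,\zeta_j(\Phi_2,0)+O(s^2)$ for some $\Phi_2$. In particular $\zeta_j(\cdot,0)$ factors through $\mathcal M_j$. Choosing $\Psi_1\in I$ in the class of $\Phi_1+\Phi_2$, we get
$$\zeta_j(\Psi+s\Psi_1,s)=O(s^2).$$

Let $\xi,\xi_1\in\mathbb M_{K,\mathbf C}^{\varepsilon'}$ correspond to $\hat\Psi,\hat\Psi_1$. The function $\gamma$ has a simple zero at $0$, so (3.6) gives
$$\Bigl(\sum_{(n,N)=1}T_n\,n^{-(k+j+2-2s)}\Bigr)(\xi+s\xi_1)=O(s).$$
These $T_n$ are simultaneously diagonalisable. Up to the Euler factors at $N$, which are omitted, the eigenvalues of $\sum T_nn^{-t}$ are the functions
$$L(f,t)\qquad\text{and}\qquad L(\chi_1,t)\,L(\chi_2,t-k-1),$$
for newforms $f$ and Dirichlet characters $\chi_1,\chi_2$. None of them vanishes at $t=k+j+2$, by the Euler product and by $L(\chi,1)\neq0$. So the inverse of the operator is holomorphic at $s=0$, and $\xi=0$.

Therefore $\Phi=0$ in $\mathcal M_j$. By Proposition 9, $\mathfrak b\in\mathcal C\otimes\mathbf C$. □

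**Lemma 15.** *The map $r$ is injective on $\mathcal C$, and $r(\mathcal C)$ contains no non-zero cuspidal class.*

*Proof.* Write an element of $\mathcal C$ as $\sum_pp\cup\mathfrak e_p$, where each $\mathfrak e_p$ is a combination of classes $\mathrm{Eis}^k(x)$ of some level $N\geq3$. By (3.9) its regulator is $\sum_p\log p\,[\mathfrak e_p]$, where the $[\mathfrak e_p]$ are rational Eisenstein classes in Betti cohomology. If this sum is cuspidal, it is zero. Then every $[\mathfrak e_p]$ is zero, because the $\log p$ are linearly independent over $\mathbf Q$.

Suppose $k\ge1$. By the distribution relations, the classes $\mathrm{Eis}^k(x)$ of level $N$ are spanned by those with $x$ of exact order $N$, taken up to sign. Their number is the number of cusps of $\Gamma(N)$. The forms $\omega_x^k$ span the space of Eisenstein series, which has the same dimension. So the Betti realisation is injective on this span, and $\mathfrak e_p=0$.

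Suppose $k=0$. Then $\mathfrak e_p$ is a constant. After averaging over $\mathrm{SL}_2(\mathbf Z/N)$, the coefficient of $g_x$ depends only on the order of $x$. So $\mathfrak e_p$ is $\mathrm{GL}_2(\mathbf Z/N)$-invariant and lies in $\mathbf Q^\times\otimes\mathbf Q$. Then $p\cup\mathfrak e_p\in K_2(\mathbf Q)\otimes\mathbf Q=0$. □

It follows that $r$ is injective on $\mathcal B_\infty$.

## 3.5 The image of the regulator

We recall the residue map of [Be2] and [Sc, §3],
$$\operatorname{Res}:H^{k,j}(Y(N))\to\bigoplus_{\text{cusps}}H^1_{\mathcal M}(\overline{\mathbf Q},\mathbf Q(j+1)).$$
It takes the residue on $E^k$ along the torus $\mathbf G_m^k$ of the Néron model, and then projects to the top component of the cohomology of the torus. For $k=j=0$ it is the tame symbol. Its kernel consists of the classes coming from the smooth compactification, and $r$ sends this kernel into the cuspidal part $\mathbb S_{K,\mathbf R}$.

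*Proof of Theorem 4.* Injectivity was proved in §3.4.

*Description of $\mathcal B^0$.* We use the argument of Manin and Drinfeld on $Y(N)$. Let $\ell\equiv1\pmod N$ be prime, and let $T_\ell$ be the sum of the pull-backs by the isogenies of degree $\ell$. For the Tate curve, these isogenies lead to the parameters $q^\ell$ and $q^{1/\ell}$, at the same cusp. They induce $[\ell]$ and the identity on $\mathbf G_m$, respectively. Hence $\operatorname{Res}\circ T_\ell=(\ell^{k+1}+1)\operatorname{Res}$.

The operator $T_\ell$ acts by the same scalar on $\mathbb M_K/\mathbb S_K$, and this scalar is not an eigenvalue on $\mathbb S_K$. So some rational polynomial $\Pi$ in $T_\ell$ satisfies $\operatorname{Res}\circ\Pi=0$ and projects $\mathbb M_K$ onto $\mathbb S_K$. It preserves $\mathcal B=\mathcal B(Y(N))$. If $r(\mathfrak b)$ is cuspidal, then $\mathfrak b=\Pi\mathfrak b$ by injectivity. Thus
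$$\mathcal B^0=\Pi\mathcal B=\{\mathfrak b\in\mathcal B:\ r(\mathfrak b)\text{ is cuspidal}\}. \tag{3.10}$$
By Lemma 15, $\mathcal B^0\cap\mathcal C=0$. By Proposition 14, $r$ is therefore injective on $\mathcal B^0\otimes\mathbf C$.

*Surjectivity.* By the Eichler–Shimura isomorphism and multiplicity one, $\varinjlim_K\mathbb S^\varepsilon_{K,\mathbf C}$ is a direct sum of distinct irreducible representations of $\mathrm{GL}_2(\mathbf A_f)$, one for each newform $f$ of weight $k+2$. By (3.10), the span of $r(\mathcal B_\infty^0)$ is a subrepresentation. It suffices to show that it has a non-zero component for each $f$.

Take $Y_1(N)$, with $N\ge4$ divisible by the level of $f$. The space $\mathbb S$ is contained in the span of the $\xi(Q;u,v)$ with $u,v\ne0$. Indeed, it is contained in the span of the symbols joining cusps in any one fixed orbit. The vertices of the Farey graph that give $u=0$ or $v=0$ are pairwise non-adjacent, so a path can avoid them by passing through their neighbours.

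Theorem 1 and (3.10) now give $L'(\mathbf T,-j)\,\mathbb S^\varepsilon\subset r(\mathcal B^0)$. The Hecke algebra of cusp forms acts faithfully on $\mathbb S^\varepsilon$. The first Fourier coefficient of $L'(\mathbf T,-j)f$ is $L'(f,-j)\ne0$. So the $f$-component is non-zero. Taking $K$-invariants gives the isomorphism for every modular curve.

*The rational structure.* Let $d\mid N$, and consider the cuspidal symbols of level $d$. On the $f$-part, each matrix coefficient of $L(\mathbf T,s)$ is the $L$-series of a form $\sum_tc_tf(t\tau)$. So $L(\mathbf T,s)=\mathcal L(s)R_d(s)$, where $R_d$ is a Dirichlet polynomial. Its coefficients are rational operators, because those of $L(\mathbf T,s)$ and $\mathcal L(s)$ are. Since $\mathcal L(-j)=0$,
$$L'(\mathbf T,-j)=\mathcal L'(-j)\,R_d(-j).$$
The projector $\Pi$ kills $r(\mathcal C)$. By Theorem 3 and Remark 12, we get $r(\mathcal B^0)=\Pi\,r(\mathcal B)\subset\mathcal L'(-j)\,\mathbb S^\varepsilon$ on $Y_1(N)$. The two sides have the same dimension over $\mathbf Q$, which proves (5). □

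*Proof of Corollary 5.* Siegel units span the units of $Y_\infty$ modulo constants [KL]. By Lemma 10 with $n=1$, the space $\mathcal O(Y_1(N))^\times\otimes\mathbf Q$ is then spanned by $\mathbf Q^\times$ and the $g_{(0,u/N)}$. Theorem 3 gives $K_N=\mathcal B^0(Y_1(N))$, and Theorem 4 applies. □

*Proof of Corollary 6.* The eigenvalues of $L(\mathbf T,s)$ on $\mathbb M_{\mathbf C}$ are the $L$-series of the normalised eigenforms in $M_{k+2}(\Gamma_1(N))$. Each is $L(f,s)$ or $L(\chi_1,s)L(\chi_2,s-k-1)$, multiplied by finitely many factors $1-\alpha p^{-s}$ with $\alpha$ an algebraic integer.

These factors do not vanish at $s=-j\le-1$. The function $L(f,s)$ has a simple zero there. Since $\chi_1\chi_2(-1)=(-1)^k$, exactly one of the two Dirichlet $L$-functions vanishes there, and its zero is simple. So $L'(\mathbf T,-j)$ is invertible.

By Proposition 14, $r$ is injective on $\mathcal B(Y_1(N))\otimes\mathbf R$. Both assertions now follow from (2). □

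## 3.6 Questions and perspectives

Theorem 4 proves the rank and regulator statements of Beilinson's conjecture for the subspace $\mathcal B^0$. The full conjecture also predicts that $\mathcal B^0$ is the whole integral motivic cohomology of the cuspidal motive. We do not prove this. Nor do we address the integrality of the classes, which for $K_2$ is a theorem of Schappacher and Scholl [SS].

All our arguments use rational coefficients. It would be interesting to find integral forms of Theorems 2 and 3, as [SV] and [Xu] do for the Manin relations in $K_2$.
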